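\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,mathtools}

\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\e}{\varepsilon}
\newcommand{\av}[1]{\langle #1 \rangle}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\allowdisplaybreaks

\title[Space-time bounds for defocusing gKdV]{Global space-time bounds for the defocusing generalized Korteweg-de Vries equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q53 (primary), 35B40, 35B45}

\begin{document}

\begin{abstract}
\noindent We show that every $H^1$ solution of the defocusing generalized Korteweg-de Vries equation satisfies $\int_\R \|u(t)\|_{L^\infty}^{10}\,dt \le C M^4E$, where $M$ and $E$ are its mass and energy and $C$ is an absolute constant. All powers $p\ge 2$ are allowed, as well as their sums. In particular, large solutions tend to zero uniformly, including in the non-integrable mass-subcritical range. We also obtain an asymptotic distribution of velocities and, for $p>5$, scattering with polynomial bounds.
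\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the long time behavior of large solutions of the defocusing generalized Korteweg-de Vries equation
\begin{equation}\label{gkdv}\tag{gKdV}
\partial_t u+\partial_x^3u=\partial_x f(u),\qquad u:\R_t\times\R_x\to\R .
\end{equation}
The model case is $f(u)=|u|^{p-1}u$ with $p\ge2$, and $p=3$ gives the defocusing modified KdV equation. With $F(v)=\int_0^vf$, the flow conserves the mass and the energy
\[
M=\int u^2\,dx,\qquad E=\int\Big(\frac12u_x^2+F(u)\Big)dx .
\]
There are no solitary waves, and one expects all solutions to disperse. The basic question is whether every solution of finite energy tends to zero in $L^\infty$, and whether it obeys a global space-time estimate in terms of $M$ and $E$.

For the defocusing Schr\"odinger equation both answers are positive, for all powers in dimension one. They come from the interaction Morawetz inequality, introduced in \cite{CKSTT04} and brought to the line in \cite{CHVZ08,CGT09,PV09}; see \cite{Vis09} for the decay.

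Much less is known for \eqref{gkdv}. Tao \cite{Tao07} discovered that, for $p\ge\sqrt3$, the center of energy travels faster than the center of mass. This prevents a solution from staying localized forever, see also Kwon and Shao \cite{KS15}. Building on this and on \cite{KKSV12}, Dodson \cite{Dod17} proved scattering in $L^2$ for the mass-critical power $p=5$. Farah, Linares, Pastor and Visciglia \cite{FLPV18} then proved scattering in $H^1$ for odd integers $p\ge7$. These two proofs argue by contradiction on a minimal non-scattering solution. They need a small data scattering theory in $L^2$ or $H^1$, which is not available for $p<5$.

In the range $p<5$, the integrable case $p=3$ with localized data is understood through inverse scattering \cite{DZ93,CL22}. For the other powers, the results we know of concern either small data \cite{HN98,MS16}, or decay in part of space along a sequence of times, as in \cite{MP19}. To our knowledge, it was open whether large solutions decay when $2\le p<5$ and $p\neq3$, even for Schwartz data.

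The small data theory rests on the nonlinear scaling operator
\begin{equation}\label{def:I}
\I u=xu-3t\big(u_{xx}-f(u)\big),
\end{equation}
which goes back to Hayashi and Naumkin \cite{HN98,HN01}. Correia, C\^ote and Vega \cite{CCV} put this method for $p=3$ in a critical form. They estimate $\I u$ in $L^2$ and turn this into pointwise bounds, using only scale-invariant quantities and the self-similar length $t^{1/3}$. Their uniqueness proof also exploits the sign of the flux in Kato's local mass identity \cite{Kato83}.

\bigskip

We answer the question above for data of any size. We show that a local $L^2$ norm, which resembles that of $\I u$ with a center varying from place to place, is controlled by a monotone quantity. The errors are integrable in time when the localization follows the self-similar length.

\section{Main results}

\subsection{Notations and functional setting}

We assume throughout that $f\in C^1(\R)$, that $f'$ is locally Lipschitz, and that
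\begin{equation}\label{H}\tag{H}
0\le \frac{2f(v)}{v}\le f'(v)\qquad\text{for all }v\ne0 .
\end{equation}
This forces $f(0)=f'(0)=0$. Any finite sum $\sum_i c_i|v|^{p_i-1}v$ with $c_i\ge0$ and $p_i\ge2$ is admissible. The class is invariant under the two scalings: if $u$ solves \eqref{gkdv} and $\mu,\ell>0$, then
\begin{equation}\label{eq:scaling}
\mu\,u(\ell^3t,\ell x)\quad\text{solves \eqref{gkdv} with nonlinearity}\quad v\mapsto\mu\ell^2f(v/\mu).
\end{equation}

We write $a\lesssim b$ for $a\le Cb$. From Lemma \ref{lem:algebra} to the end of Section \ref{sec:global}, all constants are absolute; in particular they do not depend on $f$ or $u$. The Airy group is $U(t)=e^{-t\partial_x^3}$.

For a compact time interval $J$, let $X(J)$ be the space of $u\in C(J,H^1)$ for which
\[
\|u\|_{X(J)}=\|u\|_{L^\infty_tH^1_x}+\|u\|_{L^2_xL^\infty_t}+\|u_x\|_{L^4_tL^\infty_x}+\|u_x\|_{L^\infty_xL^2_t}+\|u_{xx}\|_{L^\infty_xL^2_t}
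\]
is finite. By a \emph{solution} we mean a distributional solution which belongs to $X(J)$ for every compact $J$. Each $u_0\in H^1(\R)$ generates a unique global solution, and it conserves $M$ and $E$ (Lemma \ref{lem:cauchy}).

\subsection{Main results}

Our main theorem is the following a priori estimate.

\begin{thm}\label{th1}
There is an absolute constant $C$ such that, for every $f$ satisfying \eqref{H} and every $u_0\in H^1(\R)$, the solution of \eqref{gkdv} satisfies
\begin{equation}\label{eq:main}
\int_\R\|u(t)\|_{L^\infty}^{10}\,dt\le C\,M^4E .
\end{equation}
In particular, $\|u\|_{L^{12}(\R^2)}^{12}\le CM^5E$.
\end{thm}

Inequality \eqref{eq:main} is invariant under \eqref{eq:scaling}. It implies that all solutions disperse.

\begin{cor}\label{cor:decay}
For $2<q\le\infty$, one has $\|u(t)\|_{L^q}\to0$ as $t\to\pm\infty$. Moreover, $\|u_x(t)\|_{L^2}^2\to2E$.
\end{cor}

Our second theorem says where the mass and the energy go. They spread along rays, and on each ray they are related as for a linear wave with the corresponding group velocity.

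\begin{thm}\label{th2}
Let $u$ be as in Theorem \ref{th1}. For every $L>0$,
\begin{equation}\label{eq:Iu}
\int_1^\infty\int_{|x|\le Lt}|\I u|^2\,dx\,\frac{dt}{t^3}<\infty .
\end{equation}
Furthermore, there is a measure $\nu$ on $[0,\infty)$, of total mass $M$, such that for all $\varphi\in C_c(\R)$, as $t\to+\infty$,
\[
\int\varphi\Big(-\frac xt\Big)u^2\,dx\to\int\varphi(s)\,d\nu(s),\qquad
\int\varphi\Big(-\frac xt\Big)3u_x^2\,dx\to\int s\,\varphi(s)\,d\nu(s).
\]
\end{thm}

\subsection{Outline of the proofs, comments and complementary results}

Center the operator \eqref{def:I} at a point $(t_0,x_0)$, divide by $t_0-t$, and send this point to infinity along a ray. The limit is $3u_{xx}+su-3f(u)$, where $s$ is the speed of the ray. We use the variant
\begin{equation}\label{def:Is}
\I_su=3u_{xx}+su-g(u),\qquad g(v)=f(v)+\frac{2F(v)}v,
\end{equation}
which differs from it by at most $2|f(u)|$. In a window of width $R$, we multiply the local mass by the least possible local $L^2$ norm squared of $(\I_su,f(u))$. We call the product the \emph{defect}. As in \cite{CCV}, control of $\I_su$ yields scale-invariant pointwise bounds (Section \ref{sec:prelim}).

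In Section \ref{sec:mono} we bound the time integral of the defect, using a functional which pairs the mass and energy densities at a variable scale $R(t)$. The positivity behind this step is Tao's \cite{Tao07}, written here as a pointwise sum of squares. A functional of this type, with a time dependent scale, was used by Dodson \cite{Dod17} on almost periodic solutions. What is new is that all the errors are bounded, for an arbitrary solution, by
\[
M^2\,\frac{R^{-4}+\dot R^2}{R}.
\]
Thus the energy does not appear, and the dependence on $\dot R$ is quadratic. For the self-similar choice $R^3=\ell^3+|t-t_0|$, the total error over all times is $O(M^2\ell^{-2})$.

In Section \ref{sec:global} we cut the time axis into intervals of lengths $\ell_n^3$, on each of which the gain is a large multiple of this error. This gives $\sum\ell_n^{-2}\lesssim E/M$. On the other hand, each interval contributes $O(M^5\ell_n^{-2})$ to the integral in \eqref{eq:main}. Theorem \ref{th2} is proved in Section \ref{sec:asympt}, by an argument modeled on the construction of the asymptotic velocity in linear scattering theory \cite{DG97}.

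\bigskip

Above the mass-critical power, Theorem \ref{th1} gives a short proof of the scattering theorem of \cite{FLPV18}. It covers all real exponents and provides a bound, which the compactness argument does not (Section \ref{sec:scatt}).

\begin{prop}\label{prop:scatt}
Let $f(u)=|u|^{p-1}u$ with $p>5$, and $u_0\in H^1(\R)$. There exist $u_\pm\in H^1(\R)$ such that $\|u(t)-U(t)u_\pm\|_{H^1}\to0$ as $t\to\pm\infty$. Moreover, for some $C$ and $\kappa$ depending only on $p$,
\[
\|u\|_{L^5_xL^{10}_t(\R^2)}+\|u_x\|_{L^5_xL^{10}_t(\R^2)}\le C(1+M+E)^\kappa .
\]
\end{prop}

Let us also say what we do not prove. We obtain no scattering statement for $p<5$, even for localized data. We do not claim that the exponent $10$ is the best possible; it is the one imposed by \eqref{eq:scaling} on a bound which is linear in $E$.

\section{Preliminary estimates}\label{sec:prelim}

We use the following estimates of Kenig, Ponce and Vega \cite{KPV91,KPV93,KPV00}:
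\begin{gather}
\|\partial_xU(t)\phi\|_{L^\infty_xL^2_t}+\||\partial_x|^{1/4}U(t)\phi\|_{L^4_tL^\infty_x}+\|U(t)\phi\|_{L^5_xL^{10}_t}\lesssim\|\phi\|_{L^2},\label{eq:lin1}\\
\|U(t)\phi\|_{L^2_xL^\infty_{|t|\le1}}\lesssim\|\phi\|_{H^1},\label{eq:lin2}\\
\Big\|\partial_x\int_{t_0}^tU(t-t')h(t')\,dt'\Big\|_{L^\infty_tL^2_x\cap L^5_xL^{10}_t}\lesssim\|h\|_{L^1_xL^2_t}.\label{eq:lin3}
\end{gather}
The densities of mass and energy, and their currents, are
\begin{align*}
\rho&=u^2,& j&=3u_x^2+2uf(u)-2F(u),\\
e&=\tfrac12u_x^2+F(u),& k&=\tfrac32u_{xx}^2+2f'(u)u_x^2+\tfrac12f(u)^2 .
\end{align*}
The first lemma is standard. We give the argument because $f$ has limited regularity.

\begin{lem}[Cauchy theory and local conservation laws]\label{lem:cauchy}
For $u_0\in H^1$ there is a unique global solution. It conserves $M$ and $E$, and
\begin{equation}\label{eq:laws}
\partial_t\rho+\partial_x^3\rho=\partial_xj,\qquad\partial_te+\partial_x^3e=\partial_xk .
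\end{equation}
On a compact time interval, these laws may be tested against any smooth $\phi(t,x)$ which is bounded with its derivatives and satisfies $\partial_x\phi\in L^1_xL^\infty_t$.
\end{lem}

\begin{proof}
\emph{Step 1. Local solutions.} Let $|J|\le1$, $t_0\in J$, and $\|v\|_Y=\|v\|_{L^\infty_tL^2_x}+\|v_x\|_{L^\infty_xL^2_t}$. By \eqref{eq:lin1}, \eqref{eq:lin2} and Minkowski's inequality,
\begin{equation}\label{eq:linX}
\|v\|_{X}\lesssim\|v(t_0)\|_{H^1}+\|(\partial_t+\partial_x^3)v\|_{L^1_tH^1_x},
\end{equation}
and the same holds with $Y$ and $L^2$ in place of $X$ and $H^1$. On bounded sets, $f'$ is Lipschitz and $|f'(v)|\lesssim|v|$. Hence, for $u,v$ in a ball of $X$,
\begin{align*}
\|\partial_xf(u)\|_{L^2_tH^1_x}&\lesssim\|u\|_{L^2_xL^\infty_t}\big(\|u_x\|_{L^\infty_xL^2_t}+\|u_{xx}\|_{L^\infty_xL^2_t}\big)+\|u_x\|_{L^4_tL^\infty_x}\|u_x\|_{L^\infty_tL^2_x},\\
\|\partial_x(f(u)-f(v))\|_{L^2_{t,x}}&\lesssim\big(\|u\|_{L^2_xL^\infty_t}+\|v_x\|_{L^4_tL^\infty_x}\big)\|u-v\|_Y .
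\end{align*}
Passing from $L^2_t$ to $L^1_t$ gains $|J|^{1/2}$. So, if $|J|$ is small in terms of $\|u_0\|_{H^1}$, the Duhamel map preserves a ball for the $X$ norm and contracts it for the $Y$ distance, for which the ball is complete. The fixed point has $\partial_xf(u)\in L^2_tH^1_x$, and so is continuous in $H^1$. The second inequality also gives uniqueness.

\emph{Step 2. Conservation laws.} For a smooth solution, with $w=u_{xx}-f(u)$,
\[
\partial_t\rho=\partial_x\big(u_x^2-2uu_{xx}+2uf-2F\big),\qquad\partial_te=\partial_x\big(\tfrac12w^2-u_xw_x\big),
\]
which is \eqref{eq:laws}. In general, let $u^\e$ be a mollification of $u$ in $x$. By \eqref{eq:linX}, $u^\e\to u$ in $X(J)$. Moreover $u^\e$ solves \eqref{gkdv} with the source $\theta^\e=\partial_x\big(f(u)^\e-f(u^\e)\big)$, which is bounded in $L^2_tH^1_x$ and hence tends weakly to $0$ in that space. The source adds $2u^\e\theta^\e$ and $u^\e_x\theta^\e_x+f(u^\e)\theta^\e$ to the right-hand sides of \eqref{eq:laws}. After testing against $\phi$, these are products of a weakly null and a strongly convergent sequence. The other terms converge by the convergence in $X(J)$. Taking $\phi=1$ gives the conservation of $M$ and $E$. As $F\ge0$, the solution is global.
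\end{proof}

From now on $u\neq0$. Recall $g$ from \eqref{def:Is}, let $G(v)=\int_0^vg$, and set
\begin{gather*}
P=3u_{xx}-g(u),\qquad h=3u_x^2+ug(u),\qquad n=uf(u)-4F(u),\\
\Xi=\big(12f'(u)-6g'(u)\big)u_x^2+3f(u)^2-g(u)^2 .
\end{gather*}
Thus $\I_su=P+su$.

\begin{lem}[Algebraic identities]\label{lem:algebra}
One has
\begin{equation}\label{eq:alg}
j=h+n,\qquad6e=h-n,\qquad h=\tfrac32\rho_{xx}-uP,\qquad6k=P^2+\Xi+6\,\partial_x^2G(u).
\end{equation}
Moreover $h\ge0$, $|f|\le|g|\le\frac53|f|$, $|n|+G(u)\lesssim|uf(u)|$, and $\Xi\ge\frac29f(u)^2$.
\end{lem}

\begin{proof}
The identities follow by expansion, from $ug=uf+2F$ and $\partial_x^2G(u)=g'u_x^2+gu_{xx}$. Integrating \eqref{H} gives $0\le3F(v)\le vf(v)$. Hence $g$ has the sign of $v$, and the bounds on $h$, $g$, $n$ and $G$ follow. Finally,
\[
g'=f'+\frac{2f}v-\frac{2F}{v^2}\le2f',\qquad3f^2-g^2\ge\Big(3-\frac{25}9\Big)f^2 .\qedhere
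\]
\end{proof}

We now localize. Let
\[
\chi(z)=\frac2\pi\,\frac1{(1+z^2)^2},\qquad\chi_R(z)=\frac1R\chi\Big(\frac zR\Big),\qquad\av{\phi}=\chi_R*\phi .
\]
Then $\int\chi=1$ and $|\chi^{(m)}|\lesssim\chi$ for $m\le3$. Since $u\in X(J)$, for almost every $t$ the function $\av{u_{xx}^2}$ is finite for all $x$ and $R$; we only consider such times. Define
\[
A=\av{\rho}>0,\qquad H=\av h,\qquad N=\av n,
\]
and denote their $x$ derivatives by primes. The defect and its maximal size are
\[
V_R(t,x)=A\,\min_{s\in\R}\av{(\I_su)^2+f(u)^2},\qquad D(t,R)=R^2\sup_xV_R(t,x).
\]
Let $\sigma=\sigma(t,x)$ be the minimizing value of $s$, and $r=P+\sigma u$. Whenever $r$ appears in a convolution evaluated at $x$, the number $\sigma(t,x)$ is kept fixed. We write $V$ for $V_R$ when no confusion can arise.

\begin{lem}[Local averages]\label{lem:av}
We have $\av{ur}=0$, $|A^{(m)}|\lesssim R^{-m}A$ for $m\le3$, and
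\begin{gather}
\sigma A=H-\tfrac32A'',\qquad\sigma\ge-CR^{-2},\label{eq:sigma}\\
|H'-\sigma A'|\lesssim R^{-1}V^{1/2}+R^{-3}A,\label{eq:Hprime}\\
|N|+R|N'|+R^2|\av{G(u)}''|\lesssim V^{1/2}.\label{eq:N}
\end{gather}
Furthermore, for $R\le R'$,
\begin{equation}\label{eq:D}
D(t,R)\le D(t,R')\le(R'/R)^8D(t,R),\qquad\frac{D(t,R)}R\lesssim\int V_R\,dx .
\end{equation}
\end{lem}

\begin{proof}
Minimality gives $\av{ur}=0$, that is $\sigma A=-\av{uP}$. With \eqref{eq:alg} and $H\ge0$, this is \eqref{eq:sigma}. Next, $h=\frac32\rho_{xx}+\sigma\rho-ur$ for any fixed value of $\sigma$. Convolving with $\chi_R'$, we get
\[
H'=\tfrac32A'''+\sigma A'-\chi_R'*(ur).
\]
So \eqref{eq:Hprime} follows from the Cauchy-Schwarz inequality. So does \eqref{eq:N}, since $\av{|uf(u)|}\le V^{1/2}$.

The first part of \eqref{eq:D} holds because $\chi(z/R)\le\chi(z/R')\le(R'/R)^4\chi(z/R)$. For the second, note that $V_R(t,x')\gtrsim V_R(t,x)$ when $|x-x'|\le R$.
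\end{proof}

The next lemma turns the control of $\I_su$ into a pointwise bound. It plays the role of the decay estimates of \cite{CCV}. Set
\[
\lambda(t)=\|u(t)\|_{L^\infty},\qquad\Lambda_R(t)=\sup_xA(t,x).
\]

\begin{lem}[Pointwise estimate]\label{lem:point}
For almost every $t$ and all $R>0$,
\[
\lambda(t)^2\lesssim\Lambda_R(t)+R\,D(t,R)^{1/2}.
\]
\end{lem}

\begin{proof}
We show that $u(x)^2\lesssim A(x)+R^2V_R(x)^{1/2}$. By scaling and translation, take $R=1$ and $x=0$. Let $\|\cdot\|$ be the norm of $L^2(-1,1)$, let $\sigma=\sigma(0)\ge-C$, and put $b=3u_{xx}+\sigma u=r+g(u)$. Then $\|u\|^2\lesssim A(0)$ and $\|u\|\|b\|\lesssim V(0)^{1/2}$. So it is enough to prove
\begin{equation}\label{eq:ode}
u(0)^2\lesssim\|u\|^2+\|u\|\|b\|.
\end{equation}
If $\sigma\le1$ or $\sigma\|u\|\le\|b\|$, then $\|u_{xx}\|\lesssim\|u\|+\|b\|$, and \eqref{eq:ode} follows from $u(0)^2\lesssim\|u\|\|u\|_{H^2(-1,1)}$.

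Otherwise $\sigma>1$ and $\|u_{xx}\|\lesssim\sigma\|u\|$, so that $\|u_x\|\lesssim\sigma^{1/2}\|u\|$ by interpolation. The function $w=u^2+3u_x^2/\sigma$ satisfies $w_x=2u_xb/\sigma$. Therefore
\[
u(0)^2\le w(0)\le\int_{-1}^1\big(w+|w_x|\big)\,dx\lesssim\|u\|^2+\sigma^{-1/2}\|u\|\|b\|.\qedhere
\]
\end{proof}

The defect also limits the rate at which mass can concentrate. The speed $\sigma$ may be very large, but it drops out.

\begin{lem}[Variation of the concentration]\label{lem:transport}
For each $R>0$, the function $\Lambda_R$ is locally Lipschitz, and for almost every $t$,
\[
|\dot\Lambda_R(t)|\lesssim R^{-2}D(t,R)^{1/2}+R^{-3}\Lambda_R(t).
\]
\end{lem}

\begin{proof}
By \eqref{eq:laws}, $\partial_tA=\av j'-A'''$. This is bounded and continuous, because $\rho,j\in C(\R,L^1)$. Hence $\Lambda_R$ is locally Lipschitz. Since $A(t,x)\to0$ as $|x|\to\infty$, the supremum is attained at some $x_t$. If $\Lambda_R$ is differentiable at $t$, then $\dot\Lambda_R(t)=\partial_tA(t,x_t)$, because $t'\mapsto\Lambda_R(t')-A(t',x_t)$ is nonnegative and vanishes at $t$. Now $\av j=H+N$, so \eqref{eq:Hprime} and \eqref{eq:N} give
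\[
|\partial_tA-\sigma A'|\lesssim R^{-1}V^{1/2}+R^{-3}A .
\]
At $x_t$ we have $A'=0$, and the result follows.
\end{proof}

\section{A monotonicity formula at variable scale}\label{sec:mono}

\begin{prop}\label{prop:mono}
There is an absolute constant $C_0$ such that, for every compact interval $J$ and every Lipschitz function $R:J\to(0,\infty)$,
\begin{equation}\label{eq:mono}
\int_J\frac{D(t,R(t))}{R(t)}\,dt\le C_0ME+C_0M^2\int_J\frac{R(t)^{-4}+\dot R(t)^2}{R(t)}\,dt .
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1. The functional.} Let $a(z)=\int_0^z\chi*\chi$, and
\[
\mathcal M(t)=\iint a\Big(\frac{x-y}{R(t)}\Big)\rho(t,x)\,e(t,y)\,dx\,dy,\qquad|\mathcal M|\le\tfrac12ME .
\]
With $\tilde\chi_R(z)=\frac zR\chi_R(z)$, we have
\[
\partial_z\big[a(z/R)\big]=\chi_R*\chi_R,\qquad\partial_R\big[a(z/R)\big]=-\frac zR(\chi_R*\chi_R)=-2\,\chi_R*\tilde\chi_R .
\]
We differentiate $\mathcal M$ using \eqref{eq:laws}. The two terms containing $a'''$ cancel. Since $\chi_R$ is even and $\tilde\chi_R$ is odd, we obtain
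\begin{equation}\label{eq:Mdot}
6\dot{\mathcal M}=\int Q_1\,dx-\dot R\int Q_2\,dx,
\end{equation}
where
\[
Q_1=A\av{6k}-\av j\av{6e},\qquad Q_2=A\,(\tilde\chi_R*6e)-(\tilde\chi_R*\rho)\av{6e}.
\]
The time integral of \eqref{eq:Mdot} is justified by the approximation in Step 2 of Lemma \ref{lem:cauchy}. The only term which is not controlled by the $H^1$ norm is the one containing $u_{xx}^2$. It passes to the limit because $u^\e\to u$ in $L^2_xL^\infty_t$ and $u^\e_{xx}\to u_{xx}$ in $L^\infty_xL^2_t$.

\emph{Step 2. The main term.} By $\av{ur}=0$ and \eqref{eq:sigma},
\[
A\av{P^2}=A\av{r^2}+\sigma^2A^2=A\av{r^2}+\big(H-\tfrac32A''\big)^2 .
\]
By \eqref{eq:alg}, $\av j\av{6e}=H^2-N^2$. Therefore
\[
Q_1=A\av{r^2+\Xi}+N^2+\tfrac94(A'')^2+6A\av{G(u)}''-3HA'' .
\]
The first term is at least $\frac29V$, and the next two are nonnegative. By \eqref{eq:N}, the fourth is $O(R^{-2}AV^{1/2})$. In the last one we integrate by parts, $-\int HA''=\int H'A'$, which is allowed since $H$ and $A$ are integrable and bounded together with their derivatives. By \eqref{eq:Hprime} and the lower bound on $\sigma$,
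\[
H'A'\ge\sigma(A')^2-CR^{-1}A\big(R^{-1}V^{1/2}+R^{-3}A\big)\ge-CR^{-2}AV^{1/2}-CR^{-4}A^2 .
\]
Young's inequality now gives
\begin{equation}\label{eq:Q1}
\int Q_1\,dx\ge\frac16\int V\,dx-CR^{-4}\int A^2\,dx .
\end{equation}

\emph{Step 3. The variation of the scale.} Fix $x$ and write $6e=\sigma\rho-ur+\frac32\rho_{xx}-n$, with $\sigma=\sigma(t,x)$. The term $\sigma\rho$ cancels in $Q_2$, and $\av{ur}=0$, so that
\[
Q_2=A\;\tilde\chi_R*\big(\tfrac32\rho_{xx}-ur-n\big)-(\tilde\chi_R*\rho)\big(\tfrac32A''-N\big).
\]
Let $B=\big((1+z^2/R^2)\chi_R\big)*\rho\ge A$. By the Cauchy-Schwarz inequality,
\[
|\tilde\chi_R*(ur+n)|\lesssim B^{1/2}\av{r^2+f(u)^2}^{1/2},\qquad|\tilde\chi_R*\rho|\le(AB)^{1/2},
\]
and also $|\tilde\chi_R*\rho_{xx}|\lesssim R^{-2}B$. Together with \eqref{eq:N}, this yields $|Q_2|\lesssim(AB)^{1/2}V^{1/2}+R^{-2}AB$. Hence
\begin{equation}\label{eq:Q2}
|\dot R\,Q_2|\le\frac1{12}V+C\big(\dot R^2+R^{-4}\big)AB .
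\end{equation}

\emph{Step 4. Conclusion.} We have $\int A^2\le\int AB\le\|A\|_{L^\infty}\|B\|_{L^1}\lesssim M^2/R$. From \eqref{eq:Mdot}, \eqref{eq:Q1} and \eqref{eq:Q2},
\[
6\dot{\mathcal M}\ge\frac1{12}\int V\,dx-CM^2\,\frac{R^{-4}+\dot R^2}R .
\]
It remains to integrate over $J$ and to use \eqref{eq:D}.
\end{proof}

In particular, taking $R$ constant, $D(\cdot,R)$ is locally integrable.

\section{The global space-time estimate}\label{sec:global}

Fix $K=9C_0$. We first treat one interval on which the defect has the critical size.

\begin{lem}[Local estimate]\label{lem:local}
Let $J$ be an interval of length $\ell^3$ such that $\ell\int_JD(t,\ell)\,dt\le KM^2$. Then
\[
\int_J\lambda(t)^{10}\,dt\lesssim M^5\ell^{-2}.
\]
\end{lem}

\begin{proof}
Apply \eqref{eq:scaling} with $\mu=(\ell/M)^{1/2}$ and translate in time. We are reduced to $M=1$, $\ell=1$ and $J=[0,1]$. Write $d(t)=D(t,1)$, so that $\int_0^1d\le K$, and $D(t,R)\le d(t)$ for $R\le1$. We prove two implications.

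\emph{(a) Let $0<\theta\le1$. If $\Lambda_R(t)\lesssim R^{-\theta}$ for all $t\in J$ and $R\le1$, then $\|\lambda\|_{L^q(J)}\lesssim1$ for $q=4+4/\theta$.}

Indeed, Lemma \ref{lem:point} gives $\lambda^2\lesssim R^{-\theta}+Rd^{1/2}$. Choosing $R=(1+d)^{-1/(2+2\theta)}$, we get $\lambda^q\lesssim1+d$.

\emph{(b) Let $2\le q\le12$. If $\|\lambda\|_{L^q(J)}\lesssim1$, then $\Lambda_R(t)\lesssim R^{-6/q}$ for all $t\in J$ and $R\le1$.}

To see this, take an interval $J'\subset J$ of length $R^3$ containing $t$. By Lemma \ref{lem:transport}, the bound $\Lambda_R\le\lambda^2$ and H\"older's inequality,
\[
\Lambda_R(t)\le R^{-3}\int_{J'}\Lambda_R+\int_{J'}|\dot\Lambda_R|\lesssim R^{-3}\int_{J'}\lambda^2+R^{-2}\int_{J'}d^{1/2}\lesssim R^{-6/q}+R^{-1/2}.
\]

Since $M=1$, the hypothesis of (a) holds with $\theta=1$. Applying (a) and (b) in turn, we obtain
\[
q=8,\qquad\theta=\tfrac34,\qquad q=\tfrac{28}3,\qquad\theta=\tfrac9{14},\qquad q=\tfrac{92}9 .
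\]
As $92/9>10$, the lemma is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
\emph{Step 1. Partition of the time axis.} Given $t_1\in\R$, the function
\[
\ell\mapsto\ell\int_{t_1}^{t_1+\ell^3}D(t,\ell)\,dt
\]
is continuous by \eqref{eq:D}, and tends to $0$ with $\ell$. It reaches the value $KM^2$. If it did not, Lemma \ref{lem:local} with $\ell\to\infty$ would give $u=0$. So we can build consecutive intervals $J_n=[t_n,t_{n+1}]$, $n\ge1$, of lengths $\ell_n^3$, such that
\begin{equation}\label{eq:stop}
\ell_n\int_{J_n}D(t,\ell_n)\,dt=KM^2 .
\end{equation}

\emph{Step 2. Selection of separated intervals.} Fix $n_0$, and examine $J_1,\dots,J_{n_0}$ in order of nondecreasing length. We keep $J_m$ if its distance to each interval already kept is at least $|J_m|$. Let $S$ be the set of indices kept. Then
\begin{equation}\label{eq:sep}
\dist(J_m,J_n)\ge\max(|J_m|,|J_n|)\qquad\text{for distinct }m,n\in S .
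\end{equation}
To each discarded $J_m$ we attach some $n\in S$ with $|J_n|\le|J_m|$ and $\dist(J_m,J_n)<|J_m|$. Fix $n\in S$ and an integer $i\ge0$. The intervals attached to $n$ with $2^i\le|J_m|/|J_n|<2^{i+1}$ do not overlap, and they lie in an interval of length $9\cdot2^i|J_n|$. So there are at most nine of them. Summing over $i$ and $n$,
\begin{equation}\label{eq:vitali}
\sum_{m\le n_0}\ell_m^{-2}\lesssim\sum_{n\in S}\ell_n^{-2}.
\end{equation}

\emph{Step 3. Choice of the scale.} Define
\[
R(t)^3=\min_{n\in S}\big(\ell_n^3+\dist(t,J_n)\big).
\]
By \eqref{eq:sep}, $R=\ell_n$ on $J_n$ for every $n\in S$. Since $R^3$ is $1$-Lipschitz, $|\dot R|\le R^{-2}$. Hence
\[
\int_\R\frac{R^{-4}+\dot R^2}R\,dt\le2\sum_{n\in S}\int_\R\big(\ell_n^3+\dist(t,J_n)\big)^{-5/3}dt=8\sum_{n\in S}\ell_n^{-2}.
\]
We apply Proposition \ref{prop:mono} on $[t_1,t_{n_0+1}]$ and use \eqref{eq:stop}:
\[
KM^2\sum_{n\in S}\ell_n^{-2}\le C_0ME+8C_0M^2\sum_{n\in S}\ell_n^{-2}.
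\]
As $K=9C_0$, this means $\sum_{n\in S}\ell_n^{-2}\le E/M$.

\emph{Step 4. Summation.} By \eqref{eq:vitali}, and since $n_0$ is arbitrary, $\sum_{n\ge1}\ell_n^{-2}\lesssim E/M$. In particular $\ell_n\to\infty$, so the $J_n$ cover $[t_1,\infty)$. By Lemma \ref{lem:local},
\[
\int_{t_1}^\infty\lambda(t)^{10}\,dt\lesssim M^5\sum_{n\ge1}\ell_n^{-2}\lesssim M^4E .
\]
Letting $t_1\to-\infty$ gives \eqref{eq:main}. The $L^{12}$ bound follows from $\int u^{12}dx\le M\lambda^{10}$.
\end{proof}

\section{Asymptotic behavior for large times}\label{sec:asympt}

In this section, constants may depend on $f$, on $u$ and on the test functions.

\begin{proof}[Proof of Corollary \ref{cor:decay}]
The solution is bounded in $H^1$ and, by the equation, $\partial_tu$ is bounded in $H^{-2}$. The inequality $\|v\|_{L^\infty}\lesssim\|v\|_{H^{-2}}^{1/6}\|v\|_{H^1}^{5/6}$ then gives
\begin{equation}\label{eq:holder}
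|\lambda(t)-\lambda(t')|\lesssim|t-t'|^{1/6}.
\end{equation}
A uniformly continuous function in $L^{10}(\R)$ tends to zero at infinity, so $\lambda(t)\to0$. The other $L^q$ norms follow by interpolation with the mass. Finally, $|f(v)|\lesssim v^2$ on bounded sets, so that
\begin{equation}\label{eq:pot}
\int\big(F(u)+|uf(u)|\big)\,dx\lesssim\lambda(t)M\to0 .
\end{equation}
The conservation of energy concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
\emph{Step 1. The estimate on $\I u$.} Let $t\ge1$ and $s=-x/t$. For $\Phi\in C^\infty(\R)$ with $\Phi''$ compactly supported, set
\[
\mathcal G(t)=\int\Big(6\Phi'(s)\,e+\big(\Phi(s)-s\Phi'(s)\big)\rho\Big)dx .
\]
Both weights are locally constant outside a compact set, so $\mathcal G$ is bounded. By \eqref{eq:laws},
\[
t\,\dot{\mathcal G}=\int\Phi''(s)\big(6k-s(6e+j)+s^2\rho\big)\,dx+O(t^{-2}).
\]
By \eqref{eq:alg},
\[
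6k-s(6e+j)+s^2\rho=(\I_su)^2+\Xi+6\,\partial_x^2G(u)-3s\rho_{xx}.
\]
After two integrations by parts, the last two terms contribute $O(t^{-2})$. Thus
\begin{equation}\label{eq:Gdot}
t\,\dot{\mathcal G}=\int\Phi''(s)\big((\I_su)^2+\Xi\big)\,dx+O(t^{-2}).
\end{equation}
Choosing $\Phi''\ge0$, equal to $1$ on $[-L,L]$, we get
\begin{equation}\label{eq:prop}
\int_1^\infty\int_{|x|\le Lt}\big((\I_su)^2+\Xi\big)\,dx\,\frac{dt}t<\infty .
\end{equation}
Since $\I u=-t\big(\I_su+g(u)-3f(u)\big)$ and $\Xi\ge\frac29f(u)^2$, this proves \eqref{eq:Iu}.

\emph{Step 2. Convergence.} Now assume that $\Phi'\in C_c^\infty$. By \eqref{eq:Gdot} and \eqref{eq:prop}, $\mathcal G(t)$ has a limit $\gamma$ as $t\to+\infty$. Let $m(t)=\int\Phi(s)\rho\,dx$. By \eqref{eq:laws},
\[
t\,\dot m=\int\Phi'(s)(j-s\rho)\,dx+O(t^{-2}).
\]
As $j-6e=2n$, it follows from \eqref{eq:pot} that
\[
\frac d{dt}(tm)=\mathcal G+2\int\Phi'(s)\,n\,dx+O(t^{-2})\to\gamma .
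\]
Hence $m\to\gamma$, and then $t\dot m\to0$. The first limit defines a nonnegative measure $\nu$ on $\R$. The second, with $\Phi'=\varphi$ and \eqref{eq:pot}, shows that $\int\varphi(s)(3u_x^2-s\rho)\,dx\to0$. By density, both limits in the theorem hold for all $\varphi\in C_c(\R)$. They imply that $s\,d\nu(s)\ge0$, so $\nu$ is carried by $[0,\infty)$.

\emph{Step 3. Total mass.} Let $\phi$ be smooth, with $0\le\phi\le1$, $\phi=0$ on $[-\frac12,\frac12]$ and $\phi=1$ outside $[-1,1]$. We test the mass law on $[0,T]$ against $\phi(x/(LT))$, where $L,T\ge1$. Since $j$ is bounded in $L^1$,
\[
\int_{|x|\ge LT}u(T,x)^2\,dx\le\int_{|x|\ge LT/2}u_0^2\,dx+\frac CL ,
\]
with $C$ independent of $L$ and $T$. So no mass escapes to $|s|=\infty$, and $\nu(\R)=M$.
\end{proof}

\section{Scattering for supercritical powers}\label{sec:scatt}

\begin{proof}[Proof of Proposition \ref{prop:scatt}]
Constants now depend only on $p$. Let $\beta=(1+M+2E)^{1/2}$, so that $\|u(t)\|_{H^1}\le\beta$ for all $t$. For an interval $J$, set
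\[
Z(J)=\|u\|_{L^5_xL^{10}_t(J\times\R)}+\|u_x\|_{L^5_xL^{10}_t(J\times\R)}.
\]

\emph{Step 1. Short intervals.} In the proof of Lemma \ref{lem:cauchy}, one has $\|\partial_xf(u)\|_{L^2_tH^1_x}\lesssim\|u\|_X^p$. Hence, if $|J|\le c\beta^{-2(p-1)}$ with $c$ small, then $\|u\|_{X(J)}+\|\partial_xf(u)\|_{L^1_tH^1_x}\lesssim\beta$. By \eqref{eq:lin1}, $Z(J)\lesssim\beta$. In particular $Z$ is finite on compact intervals, and it depends continuously on their endpoints.

\emph{Step 2. Intervals of small amplitude.} By H\"older's inequality, on any interval $J$,
\begin{equation}\label{eq:nl}
\|f(u)\|_{L^1_xL^2_t}+\|\partial_xf(u)\|_{L^1_xL^2_t}\lesssim\Big(\sup_J\lambda\Big)^{p-5}Z(J)^5 .
\end{equation}
With \eqref{eq:lin1} and \eqref{eq:lin3}, we get $Z(J)\lesssim\beta+(\sup_J\lambda)^{p-5}Z(J)^5$. Define $\delta$ by $\delta^{p-5}\beta^4=c$, with $c$ small. A continuity argument shows that $Z(J)\lesssim\beta$ on every interval, bounded or not, on which $\lambda\le\delta$.

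\emph{Step 3. Conclusion.} The constant in \eqref{eq:holder} is bounded by a power of $\beta$. So we can choose $\tau=c\beta^{-\kappa_1}$, with $\kappa_1=\kappa_1(p)$, such that Step 1 applies to intervals of length $\tau$, and $\lambda$ varies by at most $\delta/2$ on each of them. Cut $\R$ into such intervals. By Theorem \ref{th1}, the number of those on which $\lambda$ exceeds $\delta$ somewhere is $O(\beta^{10}\delta^{-10}\tau^{-1})$. Step 2 applies to each component of the complement of their union. Summing, $Z(\R)$ is bounded by a constant times a power of $\beta$.

Finally, by \eqref{eq:lin3} and \eqref{eq:nl},
\[
\|U(-t)u(t)-U(-t')u(t')\|_{H^1}\lesssim\beta^{p-5}Z([t,t'])^5 .
\]
By dominated convergence, the right-hand side tends to $0$ as $t,t'\to+\infty$, and as $t,t'\to-\infty$. This gives $u_\pm$.
\end{proof}

\end{document}
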